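\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[]{Non-vanishing of central values of L-functions over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{alem}{Lemma}[section]
\numberwithin{equation}{subsection}

\newcommand{\N}{\mathbf{N}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\Gal}{\mathrm{Gal}}
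\newcommand{\ord}{\mathrm{ord}}
\newcommand{\nr}{\mathrm{nr}}

\begin{document}

\begin{abstract}
We twist the $L$-function of a Hilbert newform over a totally real field $F$ by the anticyclotomic Hecke characters of a CM extension $K/F$. If the newform does not have complex multiplication by $K$, we prove that the central value is nonzero for $100\%$ of the characters with sign $+1$, ordered by conductor. The even weights of the form, the infinity type of the characters and the ramification are arbitrary. In parallel weight two we also prove that the central zero is simple for $100\%$ of the finite order characters with sign $-1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

This paper shows that the Rankin $L$-functions in a large natural family almost never vanish at the center, except as the functional equation demands. Let $F$ be a totally real field of degree $d$, and let $K/F$ be a totally imaginary quadratic extension with quadratic character $\omega$. Let $\pi$ be the cuspidal representation of $PGL_2(\BA_F)$ generated by a Hilbert newform of any level and of weights $(2k_v)_{v|\infty}$, $k_v\ge1$. We let $\chi$ run through the characters of $\BA_K^\times/K^\times\BA_F^\times$, and write $c(\chi)\subset\CO_F$ for the conductor and $\pi_\chi$ for the automorphic induction of $\chi$. At an infinite place we have $\chi_v(z)=(z/\bar z)^{r_v}$ with $r_v\in\BZ$, and $r=(r_v)$ is called the infinity type. The characters with $r=0$ are those of finite order, and we call them ring class characters.

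{\bf Assumption.} We suppose that $\pi\not\cong\pi\otimes\omega$.

Some such assumption is needed. If $\pi$ is induced from $K$, then $L(s,\pi\times\pi_\chi)$ is a product of two Hecke $L$-functions, and both can have sign $-1$.

The sign $\epsilon(\chi)=\epsilon(1/2,\pi\times\pi_\chi)$ equals $(-1)^{|\Sigma|}$ for a finite set $\Sigma$ of places, which is recalled in Section \ref{s2,s1}. An infinite place $v$ belongs to $\Sigma$ exactly when $|r_v|<k_v$. If $|\Sigma|$ is even, Waldspurger \cite{Wa} expresses $L(1/2,\pi\times\pi_\chi)$ through a toric period on the quaternion algebra ramified at $\Sigma$. Xue \cite{Xue} made this formula explicit for characters of infinite order; see also \cite{CST}. The formula leaves open when the period is nonzero.

Here is a short form of our answer. The precise statement is Theorem \ref{main} in Section \ref{s4}.

\begin{thm}\label{short}
Fix an infinity type $r$, and order the characters of type $r$ by the norm of the conductor.

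\noindent(1) We have $L(1/2,\pi\times\pi_\chi)\ne0$ for $100\%$ of the $\chi$ with $\epsilon(\chi)=+1$.

\noindent(2) If all $k_v=1$ and $r=0$, then $L'(1/2,\pi\times\pi_\chi)\neq0$ for $100\%$ of the $\chi$ with $\epsilon(\chi)=-1$.
\end{thm}

It follows that the rank part of the Birch and Swinnerton-Dyer conjecture holds for $100\%$ of the ring class twists of any modular elliptic curve over $F$ without complex multiplication. We prove nothing about the sign $-1$ in higher weight or for $r\ne0$, and the field $K$ is fixed throughout.

When $c(\chi)$ is a growing power of one prime, non-vanishing theorems are due to Rohrlich \cite{Ro}, Vatsal \cite{Va}, Cornut--Vatsal \cite{CV} and Hsieh \cite{Hs}, among others. Those characters have density zero in our family. When $K$ varies, Michel--Venkatesh \cite{MV2} and Templier \cite{Te} obtain, for $F=\BQ$, a number of non-vanishing class group twists which is a small power of the discriminant. For general $F$, Burungale--Hida \cite{BH} and Burungale--Tian \cite{BT} use the Andr\'e--Oort conjecture to show that this number tends to infinity. The model for Theorem \ref{short} is Chinta's theorem \cite{Ch} on Dirichlet twists of prime conductor over $\BQ$.

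Like Rohrlich, Vatsal and Chinta, we average over the Galois conjugates of $\chi$. This reduces (1) to a quantitative form of the mixing conjecture of Michel--Venkatesh \cite{MV1} over $F$. Over $\BQ$ that conjecture has been treated by Khayutin \cite{Kh}, Blomer--Brumley--Khayutin \cite{BBK} and, unconditionally but without a rate, by Kim \cite{Ki}. Section \ref{s3,s3} averages over translates at many split primes and counts the cells on which the average is large. This scheme goes back to Linnik and is also the one used in \cite{Ki}. One must then show that the CM points do not crowd into few cells. Instead of counting lattice embeddings, we prove this with an auxiliary polynomial and the product formula, using that the points have small height. The zero estimate is a quantitative case of Andr\'e--Oort, proved with ideas of Edixhoven \cite{Ed} and Moonen \cite{Mo}.

Part (2) is deduced from part (1) for characters of infinite order. At an inert prime dividing the conductor, the logarithm of a Heegner point is congruent, after scaling, to a period with $r_v=\pm1$ at one place. This is an elementary relative of the $p$-adic formulas of \cite{BDP}, \cite{LZZ} and \cite{AI}. A nonzero period can satisfy only a few such congruences.

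\subsection{Notations}\label{s1,s1}
We write $\BA=\BA_F$ and view $\Qb$ inside $\BC$. The letter $T$ denotes the torus $K^\times/F^\times$ over $F$, and $T_v^0$ is the maximal compact subgroup of $T(F_v)$. If $v$ is not split then $T_v^0=T(F_v)$. If $v$ is split we fix $\ord_v:T(F_v)/T_v^0\cong\BZ$. The finite group $T(F)\cap\prod_vT_v^0$ is denoted by $\mu_K$, and $h_T$ is the order of $T(F)\backslash T(\BA)/\prod_vT_v^0$. The quotients $[T]=T(F)\backslash T(\BA)$ and $[G]=G(F)\backslash G(\BA)$ carry their invariant probability measures.

We use $\N$ for the absolute norm of an ideal, $\nr$ for the reduced norm, and $h$ for the absolute logarithmic height. For $\alpha\in T(F)$ we put $h(\alpha)=h(\alpha/\bar\alpha)$. Euler's function is $\phi$, and $\nu(n)$ is the number of prime factors of $n$.

The norm of a prime $\fq$ of $F$ is written $q$. If $\fq$ is unramified in $K$, then
$$C_\fq=(\CO_K/\fq)^\times/(\CO_F/\fq)^\times$$
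is a cyclic quotient of $T_\fq^0$ of order $n_\fq=q-\omega(\fq)$. For squarefree $c$ we put $C_c=\prod_{\fq|c}C_\fq$.

The variable $X$ is large, and $\Lambda=\log X$. Implied constants and the constants $A$ may depend on $\pi$, $K$ and the data fixed in Section \ref{s2}. They never depend on $X$, $c$, $\sigma$ or $\chi$.

\section{Preliminaries}\label{s2}

We first divide the characters into families on which the quaternion algebra and the test vector can be kept fixed. We then collect the facts about CM points that will be used.

\subsection{Families of characters}\label{s2,s1}
Fix $r$ and a character $\chi_0$ of type $r$. Let $E_0$ be the Galois closure of $K$ over $\BQ$. Let $S$ be the set of all places of $F$ above a finite set of places of $\BQ$. We take $S$ so large that it contains
\begin{itemize}
\item the infinite places and the places above all small primes;
\item the places above the primes at which $E_0$, $\pi$ or $\chi_0$ ramify;
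\item a prime $\fp$ which is inert in $K$ and at which $\pi$ is unramified;
\item a prime $v_0$ above a rational prime that splits completely in $E_0$;
\end{itemize}
and so large that $T(F_S)$ surjects onto the class group of $T$.

An ideal $c$ is called \emph{admissible} if it is prime to $S$ and $\N c$ is squarefree. Let $\eta$ be a character of $T_S^0=\prod_{v\in S}T_v^0$ with infinity type $r$. We denote by $\CX=\CX(S,\eta)$ the set of $\chi$ such that $\chi|T_S^0=\eta$ and the prime-to-$S$ part $c$ of $c(\chi)$ is admissible. For $\chi\in\CX$ we simply call $c$ the conductor, and $\CX(X)$ is the subset where $\N c\le X$. By Lemma \ref{a1} it is enough to treat these families one at a time.

Let $\Sigma$ be the set of $v$ with $\mathrm{Hom}_{T(F_v)}(\pi_v\otimes\chi_v,\BC)=0$. By Tunnell and Saito (see \cite{YZZ}, Chapter 1), $\Sigma$ consists of non-split places where $\pi_v$ is square integrable, the corresponding space for the Jacquet--Langlands transfer of $\pi_v$ is nonzero at these places, and $\epsilon(\chi)=(-1)^{|\Sigma|}$. In particular $\Sigma\subset S$, and $\Sigma$ is constant on $\CX$. Until Section \ref{s4,s2} we assume that $|\Sigma|$ is even.

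\subsection{Special vectors}\label{s2,s2}
Let $B\supset K$ be the quaternion algebra ramified at $\Sigma$, let $G=B^\times/F^\times$, and let $\pi^B$ be the transfer of $\pi$ to $G$. For $v\notin S$ choose $U_v\cong PGL_2(\CO_v)$ containing $T_v^0$. We fix a nonzero pure tensor $\varphi\in\pi^B$ which is invariant under these $U_v$ and satisfies
$$\varphi(gt)=\eta(t)^{-1}\varphi(g)\qquad(t\in T_S^0).$$
Such a vector exists by the definition of $\Sigma$ at the non-split places, and by the Kirillov model at the split ones. It is bounded, and so are its archimedean derivatives. Let $U=\prod U_v$ be a neat open compact subgroup fixing $\varphi$.

Let $\fq\notin S$. The vertex of the tree fixed by $U_\fq$ has $n_\fq$ neighbors which are not fixed by $T_\fq^0$, and $C_\fq$ permutes them simply transitively. Choose $g_\fq\in G(F_\fq)$ moving the vertex to one of them, and put $g_c=\prod_{\fq|c}g_\fq$. Let $s_\fq(j)$ be the value of the zonal spherical function of $\pi_\fq$ at distance $j$. It is real. By the bound of Gelbart--Jacquet \cite{GJ}, and because $q$ is not small,
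\begin{equation}\label{sph}
|s_\fq(1)|\le1/2,\qquad|s_\fq(2)|\le1/2.
\end{equation}

For admissible $c$, let $\mathrm{Cl}_c$ be the quotient of $[T]$ by $T_S^0$ and by the kernel of $\prod_{v\notin S}T_v^0\to C_c$. There is an exact sequence $\mu_K\to C_c\to\mathrm{Cl}_c$, the last map has cokernel of order $h_T$, and $\mu_K$ injects into each $C_\fq$. We always represent elements of $\mathrm{Cl}_c$ by finite ideles. For $\chi\in\CX$ of conductor $c$ define the period
$$P(\chi)=\sum_{t\in\mathrm{Cl}_c}\chi(t)\varphi(tg_c).$$
By Waldspurger's theorem \cite{Wa},
\begin{equation}\label{wald}
P(\chi)\ne0\ \Longrightarrow\ L(1/2,\pi\times\pi_\chi)\ne0.
\end{equation}

Let $\mu_c$ be the measure on $[G]$ given by $\mu_c(\Psi)=\int_{[T]}\Psi(tg_c)dt$.

\begin{lem}\label{hecke}
Let $\Psi$ be a smooth function on $[G]$ whose archimedean derivatives of order at most $3d$ are $O(1)$. Suppose that $\Psi$ is invariant under a subgroup of index $i$ in $U$ which contains $U_\fq$ for all $\fq|c$. Then
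$$\mu_c(\Psi)=\int_{[G]}\Psi+\omega(\nr\, g_c)\int_{[G]}\Psi\cdot(\omega\circ\nr)+O(i^{1/2}\N c^{-1/5}).$$
\end{lem}
\begin{proof}
Let $\mathbf T_\fq$ be the sum over the $q+1$ neighbors. If $\fq$ is split, the two neighbors fixed by $T_\fq^0$ are translates by $T(F_\fq)$. Hence
$$\mu_c(\Psi)=\mu_1\Big(\prod_{\fq|c}\frac{\mathbf T_\fq-1-\omega(\fq)}{n_\fq}\,\Psi\Big).$$
On the orthogonal complement of the characters in $L^2([G])$ we have $\|\mathbf T_\fq\|\le2q^{3/4}$ by \cite{GJ}, so the product has norm at most $\N c^{-1/5}$ there. Sobolev's inequality on the compact set $[T]$ gives the error term. The only characters of $[G]$ which are trivial on $[T]$ are $1$ and $\omega\circ\nr$, and they give the main terms.
\end{proof}

We also need a truncation when $[G]$ is not compact. Fix a compact right $U$-invariant set $\mathcal C\subset G(\BA_f)$ with $G(\BA)=G(F)G(F_\infty)\mathcal C$. Let $\mathcal K_\varepsilon\subset[G]$ be the image of $\{g_\infty:\|\mathrm{Ad}\,g_\infty\|\le\varepsilon^{-A}\}\times\mathcal C$. By reduction theory its complement has volume $O(\varepsilon)$ for a suitable $A$. Lemma \ref{hecke}, applied to a smoothing of the complement, gives
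\begin{equation}\label{tail}
\mu_c([G]-\mathcal K_\varepsilon)\ll\varepsilon+\N c^{-1/5}.
\end{equation}

\subsection{Shimura varieties and CM points}\label{s2,s3}
If $B$ is split at some infinite place, put $B'=B$ and $U'=U$. If $B$ is totally definite, let $B'\supset K$ be obtained from $B$ by changing the invariants at $\fp$ and at one infinite place. In that case we identify the two algebras at the other finite places, compatibly with $K$. We take $U^\fp$ neat, and obtain $U'$ from $U$ by using the units of the maximal order at $\fp$. Put $G'=B'^\times/F^\times$ and
$$M=G'(F)\backslash(\BC-\BR)^{d'}\times G'(\BA_f)/U',$$
where $d'\ge1$ is the number of infinite places at which $B'$ is split.

The variety $M$ is smooth. It is defined, together with each of its geometric components, over a number field $E\supset E_0$ which is unramified outside $S$. We embed its Baily--Borel compactification in a projective space $\BP$ over $E$ by forms of large parallel weight. Heights and degrees refer to this embedding, and to the Segre embedding on $M\times M$. The two pull-backs of $\CO(1)$ to a Hecke correspondence are isomorphic.

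Let $z_0\in(\BC-\BR)^{d'}$ be a fixed point of $T(F)$, and put $x(g)=[z_0,g]\in M(\Qb)$ for finite adelic $g$. By the reciprocity law \cite{De}, every $\gamma\in\Gal(\Qb/E)$ has an element $t_\gamma\in T(\BA_f)$ such that
\begin{equation}\label{rec}
\gamma x(g)=x(t_\gamma g)
\end{equation}
for all $g$ and at all levels.

\begin{lem}\label{cm}
Let $c$ be admissible.

\noindent(1) Every element of $C_c$ is the image of some $t_\gamma$ which is a unit and is trivial at the places not dividing $\N c$.

\noindent(2) We have $h(x(tg_c))\ll\log(2\N c)$ for all $t\in T(\BA_f)$.
\end{lem}
\begin{proof}
(1) The element $t_\gamma$ is the reflex norm of an idele of $E$, that is, the product of its norms to $K$ along $d'$ embeddings $K\to E$ which are distinct on $F$. Let $\fq|c$, and choose a prime $\lambda$ of $E$ inducing $\fq$ along one of them. Since $\fq$ has degree one, $\lambda$ induces other primes above $q$ along the others, and those do not divide $c$. As $E_\lambda$ is unramified, its units surject onto $T_\fq^0$.

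(2) We may take $t$ in a fixed compact set. On its component, the point $x(tg_c)$ is then represented by $\beta z_0$, where $\beta$ lies in a fixed order of $B'$ and has totally positive norm with $\N(\nr\,\beta)\ll\N c$. A finite cover of the component carries a family of polarized abelian varieties with rational homology $B'\otimes_FK$, and the resulting map to a Siegel variety is quasi-finite and defined over $\Qb$ (\cite{De}, Section 6). The element $\beta$ gives an isogeny of degree $O(\N c^{A})$ from the fiber at $z_0$ to the fiber at $\beta z_0$. By \cite{Fa} the Faltings height of the latter is $O(\log(2\N c))$, and so is the height of its moduli point. Along a quasi-finite map, the height on the source is bounded linearly by the height on the target.
\end{proof}

Next we extend $x$ to a map $[G]\to M(\BC_w)$ for a suitable complete field $\BC_w\supset\Qb$.

{\bf Indefinite case.} Put $\BC_w=\BC$, $G_w=G(F_\infty)$, $\mathcal D=(\BC-\BR)^{d'}$ and $o=z_0$.

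{\bf Definite case.} Let $\BC_w$ be the completed algebraic closure of $F_\fp$. Put $G_w=G(F_\fp)$ and $\mathcal D=\mathcal H_\fp\times\BZ/2\BZ$, where $\mathcal H_\fp$ is Drinfeld's upper half plane. The theorem of \v Cerednik--Drinfeld \cite{BZ}, \cite{Var} gives
$$M^{\rm an}=G(F)\backslash\mathcal D\times G(\BA_f^\fp)/U^\fp$$
over a finite extension of $F_\fp$, compatibly with the Hecke action away from $\fp$. In the tower of all levels $U^\fp$, write our CM point as $[o,g]$. It is fixed by a non-torsion $\alpha\in T(F)$, so $\beta o=o$ and $\beta g=g\alpha$ for some $\beta\in G(F)$. By Skolem--Noether we may assume $\beta=\alpha$. Then $o$ is fixed by $T(F_\fp)$ and $g\in T(\BA_f^\fp)$. After conjugating the identification of the two groups by $g$, we may assume $g=1$.

In both cases $x(g)=[g_wo,g^w]$ defines the required map, where $g^w$ is the finite part of $g$ away from $w$. For $t\in T(\BA)$ we have $x(tg_c)=x(t_fg_c)$.

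There is a polydisc $D\subset\mathcal D$ centered at $o$ with the following property.
\begin{equation}\label{chart}
\begin{array}{l}
\text{For each $g\in G(\BA)$, the map $z\mapsto[g_wz,g^w]$ sends $D$ into a standard}\\
\text{affine chart of $\BP$, with all coordinates of absolute value at most $2$.}
\end{array}
\end{equation}
On compact subsets of $[G]$ this follows from continuity. If $[G]$ is not compact, the boundary of $M$ is a finite set of cusps, and the image of $D$ shrinks to a cusp as $g$ tends to it. Let $D'$ be a concentric polydisc of at most half the radius. Let $\Omega_\rho$ be the ball of radius $\rho$ about $1$ in $G(F_\infty)$. We fix $\Omega=\Omega_{\rho_0}$ such that $\Omega o\subset D'$ in the indefinite case. In the definite case we shrink $U_\fp$ so that $U_\fp o\subset D'$.

The last fact is Shimura's reciprocity law for nearly holomorphic forms. For $\gamma\in\Gal(\Qb/E_0)$, let $\chi^\gamma$ be the character with the same infinity type as $\chi$ which equals $\gamma\circ\chi$ on $T(\BA_f)$.

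\begin{lem}\label{rational}
One can choose $\varphi$ and a number field $E'\supset E$ with the following property. For $\chi\in\CX$ and $\gamma\in\Gal(\Qb/E')$, the number $P(\chi)$ is algebraic, $\chi^\gamma\in\CX$, and $\gamma P(\chi)$ is a root of unity times $P(\chi^\gamma)$.
\end{lem}
\begin{proof}
It suffices to have $\varphi(g)\in\Qb$ and $\gamma\varphi(g)=\varphi(tg)$ for all $g\in G(\BA_f)$, with $t\in T(\BA_f)\cap U$ depending only on $\gamma$. In the definite case, the restriction of $\varphi$ to $G(\BA_f)$ is a coordinate of an algebraic modular form, and we can take $t=1$.

In the indefinite case $\pi^B_f$ is a space of holomorphic sections of an automorphic vector bundle, and it has a model over a number field \cite{Ha}. Choose the finite part $f$ of $\varphi$ rational over $E'$, and choose the components of $z_0$ according to the signs of the $r_v$. Up to a constant, $\varphi(g)$ is then one Taylor coefficient of the translate $gf$ at $z_0$, in the disc coordinates. In other words it is the projection of a jet of $gf$ onto an eigenline for $T(F)$. The eigencharacters have multiplicity one, so this projection is algebraic. Enlarge $E'$ so that the point $x(1)\in M$, the projection and a basis of the line are rational over it. Then (\ref{rec}) holds with $t_\gamma\in U$, and $\gamma\varphi(g)=\varphi(t_\gamma g)$.
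\end{proof}

\section{Correlations of CM points}\label{s3}

Let $c$ be admissible and $\sigma\in T(\BA_f)$. In this section we bound the correlation
$$I(\sigma)=\int_{[T]}\varphi(\sigma tg_c)\overline{\varphi(tg_c)}\,dt.$$
There is no decay if the points
$$P_t=(x(\sigma tg_c),\,x(tg_c))\in M\times M$$
lie on a Hecke correspondence of small degree. We therefore call $\sigma$ \emph{$Y$-short} if $\sigma T(F)$ contains an element $\sigma'$ such that
$$\prod_{v\text{ split}}\N v^{|\ord_v\sigma'|}\le Y,$$
and such that $\sigma'_\fq$ lies in the kernel of $T_\fq^0\to C_\fq$ for every $\fq|c$ with $q>Y$. Both this property and $|I(\sigma)|$ depend only on the class of $\sigma$ in $\mathrm{Cl}_c$.

\subsection{Subvarieties of small degree}\label{s3,s1}
Here we use only the complex uniformization of $M$, so the definite and indefinite cases are the same.

\begin{prop}[Zero estimate]\label{zero}
There is a constant $A$ with the following property. Let $\Delta\ge2$ and $\N c>\Delta^A$. If some $P_t$ lies on a closed $E$-subvariety $Z\subset M\times M$ of dimension less than $2d'$ and degree at most $\Delta$, then $\sigma$ is $\Delta^A$-short.
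\end{prop}
\begin{proof}
Fix $\alpha\in T(F)$ which is not a unit at $v_0$ and lies in $U'_v$ at every other finite place. Let $a\in T(F_{v_0})$ be its component at $v_0$, and let $u$ be its image in $C_c$. Since $v_0$ lies above a prime that splits completely in $E_0$, the values $\lambda_\tau$ of $\alpha/\bar\alpha$ at the $d'$ places $\tau$ are multiplicatively independent. Put
$$p_t(z,z')=([z,\sigma tg_c],[z',tg_c]),$$
and let $Z_t$ be the germ of $p_t^{-1}(Z)$ at $(z_0,z_0)$. We have
\begin{equation}\label{rot}
p_{ta}=p_{tu^{-1}}\circ\alpha^{-1}.
\end{equation}
So $P_{ta}=P_{tu^{-1}}$, and this is a conjugate of $P_t$ over $E$ by Lemma \ref{cm}.

We first arrange that $Z$ is irreducible over $E$, is smooth at $P_t$, and satisfies $Z_t=Z_{ta}$. Pass to an $E$-component through $P_t$. If it is singular at $P_t$, a form of degree at most $\deg Z$ vanishes at $P_t$ and not on $Z$. If it is smooth, let $f_1,f_2$ be the two \'etale maps of the Hecke correspondence $(a,a)$ on $M\times M$. Let $P_t'$ be the natural point with images $P_t$ and $P_{ta}$, and let $Z'$ be the $E$-component of $f_1^{-1}Z$ through it. If $f_2(Z')\subset Z$ then $Z_t=Z_{ta}$, because both germs are smooth of the same dimension. Otherwise some form over $E$ of degree at most $\deg Z$ vanishes on $Z$, hence at $P_{ta}$, but not on $f_2(Z')$. Thus whenever a condition fails, $P_t$ lies on an $E$-subvariety of smaller dimension and of degree $O((\deg Z)^2)$. After at most $2d'$ steps all conditions hold, and $\deg Z\le\Delta^{O(1)}$.

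The equality $Z_t=Z_{ta}$ says that $f_1^{-1}Z$ and $f_2^{-1}Z$ agree near $P'_t$. This is preserved by Galois conjugation. By Lemma \ref{cm} and (\ref{rot}) we get
$$Z_{tu'}=Z_{tu'a}=\alpha Z_{tu'u^{-1}}\qquad(u'\in C_c).$$
Therefore $Z_t=\alpha^jZ_t$, where $j$ is the order of $u$. In disc coordinates centered at $z_0$, the element $\alpha$ multiplies $(z_\tau,z'_\tau)$ by $\lambda_\tau^{\pm1}$. By multiplicative independence, the formal ideal of $Z_t$ is homogeneous in each pair $(z_\tau,z_\tau')$. A smooth cone is linear. Hence $Z_t$ is the germ of a linear space $\CW=\bigoplus_\tau\CW_\tau$ with $\CW_\tau\subset\BC^2$.

The map $p_t$ identifies a component of $M\times M$ with the quotient of the unit polydisc by $\Gamma\times\Gamma'$, for two torsion-free lattices $\Gamma,\Gamma'\subset G'(F)$. Let $\CW^0$ be the intersection of $\CW$ with the polydisc, and let $\Gamma_Z\subset\Gamma\times\Gamma'$ be its stabilizer. Then $\Gamma_Z\backslash\CW^0$ is the normalization of the geometric component $Z^0$ through $P_t$. It is quasi-projective and has finite volume.

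Suppose that some $z_\tau$ vanishes on $\CW$. For $(\gamma,\gamma')\in\Gamma_Z$ the element $\gamma$ then fixes the $\tau$-component of $z_0$, so $\gamma\in T(F)\cap\Gamma=1$. All coordinates of $z$ descend to bounded holomorphic functions on a quasi-projective variety, and are constant. So the first projection of $Z$ has at most $\deg Z$ points. But it contains the points $x(\sigma tu'g_c)$ for $u'\in C_c$, and there are at least $|C_c|/|\mu_K|\gg\N c^{1/2}$ of these. This is impossible if $A$ is large. The same applies to $z'_\tau$.

Thus each $\CW_\tau$ is $\BC^2$ or a line $z_\tau=\beta_\tau z'_\tau$ with $\beta_\tau\neq0$, and at least one is a line. The second projection of $Z^0$ is dominant, so $\Gamma_Z$ projects onto a subgroup of finite index in $\Gamma'$. That subgroup is Zariski dense in $G'$. If $\CW_\tau$ is a line, then $\gamma=\beta_\tau\gamma'\beta_\tau^{-1}$ in $PGL_2(\BC)$ for all $(\gamma,\gamma')\in\Gamma_Z$. So conjugation by $\beta_\tau$ is defined over $F$. Since $G'$ is adjoint, $\beta_\tau$ comes from an element $\beta\in T(F)$, and all the lines give the same $\beta$. If some $\CW_\tau$ were $\BC^2$, then $\Gamma_Z\backslash\CW^0$ would be a bundle of polydiscs over a finite cover of a component of $M$, and would have infinite volume. Hence, with $\sigma'=\beta^{-1}\sigma$,
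$$Z^0=\{([z,\sigma'tg_c],[z,tg_c])\}.$$

At a finite place $v$ where $B'$ is split, let $d_v$ be the distance by which $g_c^{-1}\sigma'g_c$ moves the base vertex. By strong approximation, the second projection of $Z^0$ has degree $\gg\prod_v\N v^{d_v}$. This degree is at most $\deg Z$. At split $v$ we have $d_v\ge|\ord_v\sigma'|$. For $\fq|c$ we have $d_\fq=0$ only if $\sigma'_\fq$ lies in the kernel of $T_\fq^0\to C_\fq$. So $\sigma$ is $\Delta^A$-short.
\end{proof}

\subsection{Auxiliary polynomials}\label{s3,s2}
Let $\fl_1,\dots,\fl_n$, with $n\ge1$, be distinct primes of norm at most $\ell$ which split in $K$ and are prime to $cS$. Choose $a_i\in T(F_{\fl_i})$ with $\ord_{\fl_i}a_i=1$. Put
$$V=U\cap\bigcap_ia_iUa_i^{-1},\qquad b=[U:V]=\prod_i(\N\fl_i+1).$$
A \emph{cell} is a subset of $[G]\times[G]$ of the form $g\Omega V\times g'\Omega V$. About $b^2$ cells are needed to cover a fixed compact set. The next result says that the CM points need almost as many.

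\begin{prop}[Non-concentration]\label{cells}
There is a constant $A$ with the following property. Suppose that $\N c>b^A$ and that $\sigma$ is not $b^A$-short. Let $0<\varepsilon<1/2$ and $H=\varepsilon^{-1}n\ell\log(2\N c)$. Then a union of at most $b^2H^{-A}$ cells contains $(\sigma tg_c,tg_c)$ only for a set of $t\in[T]$ of measure at most $\varepsilon$.
\end{prop}
\begin{proof}
Fix a geometric component of $M\times M$, and let $\widetilde M$ be its preimage at level $V\times V$. It is defined over $E$, and is geometrically irreducible by strong approximation. The $2n$ points $x(ga_i)$, $x(g'a_i)$ define a map $\widetilde M\to\BP^{2n}$. A general fiber of $\widetilde M$ over $M\times M$ has $b^2$ points. It maps bijectively onto a product of $2n$ finite sets, two of each size $\N\fl_i+1$. Forms of degree $j$ interpolate arbitrary values at $j+1$ points. Hence there are $b^2$ monomials, of degree $\N\fl_i$ in the corresponding factors, which are linearly independent on $\widetilde M$.

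Consider the $2^{b^2}$ sums of subsets of these monomials. On a given cell, dehomogenize them using the charts (\ref{chart}) for the elements $ga_i$ and $g'a_i$. They become analytic functions on $D\times D$, bounded by $b^22^{2n\ell}=e^{O(n\ell)}$. The points of the cell have parameters in $D'\times D'$. Scale the coordinates so that $D$ has radius one. In the definite case all Taylor coefficients lie in a fixed finite extension of $F_\fp$.

Let $R=A_1H$, with $A_1$ a large constant. Record the Taylor coefficients of total degree less than $R$, up to an error $e^{-R}$. This gives $\exp(O(R^{2d'+1}))$ possibilities on each cell. If $A$ is large in terms of $A_1$, there are fewer than $2^{b^2}$ possibilities on all the given cells together. So two of the sums have the same record. Their difference $Q$ has coefficients $0,\pm1$ and does not vanish identically on $\widetilde M$. Let $\|Q\|$ denote its absolute value when the coordinates in each factor $\BP$ are scaled to have maximum one. Cauchy's estimate for the terms of degree at least $R$ gives
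\begin{equation}\label{small}
\|Q\|_w\le e^{-R/2}\quad\text{on all the given cells.}
\end{equation}

The divisor of $Q$ maps to an $E$-subvariety of $M\times M$ of dimension less than $2d'$ and degree $O(b^3)$. By Proposition \ref{zero} it contains no $P_t$. So $Q$ is nonzero at each of our points $(\sigma tg_c,tg_c)$ that lies in $\widetilde M$. The $2n$ images of such a point in $\BP$ have the form $x(t'g_c)$, and so have height $O(\log(2\N c))$ by Lemma \ref{cm}. Also $\|Q\|\le1$ at finite places and $\|Q\|\le b^2$ at infinite places. By the product formula, the mean of $\max(0,-\log\|Q\|_w)$ over the conjugates of the point over $E$ is
$$O(n\ell\log(2\N c))=O(\varepsilon H).$$
So the proportion of conjugates satisfying the inequality in (\ref{small}) is $O(\varepsilon/A_1)$. By (\ref{rec}) conjugation acts by translations of $t$, which preserve the measure. Summing over the components of $M\times M$ proves the claim.
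\end{proof}

\subsection{Decay of correlations}\label{s3,s3}
From now on $Y=\exp(\Lambda^{1/7})$.

\begin{prop}\label{mix}
Let $\exp(\Lambda^{1/2})\le\N c\le X$. If $\sigma$ is not $Y$-short, then
$$I(\sigma)\ll\exp(-\Lambda^{1/10}).$$
\end{prop}
\begin{proof}
Take $\varepsilon=\exp(-\Lambda^{1/10})$, $n=\lfloor\Lambda^{1/9}\rfloor$ and $\ell=\Lambda^2$. There are enough primes $\fl_i$, because $c$ has $O(\Lambda)$ prime factors. We have $\log b\ll\Lambda^{1/9}\log\Lambda$ and $H\le\varepsilon^{-2}$, so Proposition \ref{cells} applies. Define
$$\Phi(g,g')=2^{-n}\sum_a\varphi(ga)\overline{\varphi(g'a)},$$
where $a$ runs through the products of the subsets of $\{a_1,\dots,a_n\}$. This function is invariant under $V\times V$, and it and its first archimedean derivatives are $O(1)$. Since each $a$ lies in $T(\BA)$ and commutes with $g_c$,
$$I(\sigma)=\int_{[T]}\Phi(\sigma tg_c,tg_c)\,dt.$$
By (\ref{sph}),
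$$\|\Phi\|_2^2=\|\varphi\|_2^4\prod_{i=1}^n\frac{1+s_{\fl_i}(1)^2}2\ll(5/8)^n,$$
which is smaller than any fixed power of $\varepsilon$.

Cover $\mathcal K_\varepsilon$ by $\varepsilon^{-O(1)}$ sets $g\Omega_\varepsilon U$ with $g\in\mathcal K_\varepsilon$. The map $y\mapsto gy$ from $\Omega_\varepsilon U$ to $[G]$ has fibers of size $\varepsilon^{-O(1)}$. Therefore
$$\int_{(\Omega_\varepsilon U)^2}|\Phi(gy,g'y')|^2\,dy\,dy'\le\varepsilon^{-O(1)}\|\Phi\|_2^2.$$
Split $(\Omega_\varepsilon U)^2$ into $b^2$ pieces according to the cosets of $V\times V$. Each piece maps into a cell, and $\Phi$ varies by $O(\varepsilon)$ on it. Hence $\Phi=O(\varepsilon)$ on $\mathcal K_\varepsilon\times\mathcal K_\varepsilon$ outside at most
$$b^2\varepsilon^{-O(1)}\|\Phi\|_2^2\le b^2H^{-A}$$
cells. These cells contribute $O(\varepsilon)$ to $I(\sigma)$ by Proposition \ref{cells}. The complement of $\mathcal K_\varepsilon\times\mathcal K_\varepsilon$ contributes $O(\varepsilon)$ by (\ref{tail}).
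\end{proof}

\section{Galois conjugates and main theorem}\label{s4}

We first average $|P(\chi)|^2$ over the conjugates of $\chi$ and show that the mean is positive. Then we relate Heegner points to such periods by a congruence. The main theorem follows from these two steps.

\subsection{Central values}\label{s4,s1}
For $\chi\in\CX(X)$ of conductor $c$ put
$$J(\chi)=\frac{|C_c|}{\text{order of }\chi|C_c}\ \prod_{\fq|c}2^{\nu(n_\fq)}.$$
Let $c_1$ be the product of the primes $\fq|c$ with $q\le Y$. We call $\chi$ \emph{typical} if:
\begin{itemize}
\item[(T1)] $J(\chi)\le\exp(\Lambda^{1/20})$;
\item[(T2)] $\N c_1\le\exp(\Lambda^{1/5})$;
\item[(T3)] $c$ has a prime factor $\fq_0$ of norm $q_0\ge\exp(\Lambda^{1/2})$ such that every non-torsion $\alpha\in T(F)$ with $h(\alpha)\le\Lambda^{1/6}$ has order at least $q_0^{1/3}$ in $C_{\fq_0}$.
\end{itemize}
In (T3) the bound on the height forces $\alpha$ to be a unit at $\fq_0$.

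\begin{prop}\label{values}
If $X$ is large and $\chi$ is typical, then $P(\chi)\ne0$. Consequently $P(\chi)=0$ for only $O(X^2\Lambda^{-1/30})$ characters in $\CX(X)$.
\end{prop}
\begin{proof}
The second assertion follows from the first and Lemma \ref{a2}.

Enlarge $E'$ to contain the values of $\chi_0$ on $T(\BA_f)$. Fix $e_0\ge1$ such that $(\eta/\chi_0)^{e_0}$ is trivial on $T_S^0$ and the maximal abelian subfield of $E'$ lies in the $e_0$-th cyclotomic field. The character $\xi=\chi/\chi_0$ has finite order, and $\xi^{e_0}$ is a character of $\mathrm{Cl}_c$. For every $j\equiv1\pmod{e_0}$ prime to the order of $\xi$, the character $\chi\xi^{j-1}$ is conjugate to $\chi$ over $E'$. Let $W(\sigma)$ be the mean of $\xi(\sigma)^{j-1}$ over these $j$.

Suppose that $P(\chi)=0$. By Lemma \ref{rational} all the $P(\chi\xi^{j-1})$ vanish. Expanding the mean of their squared absolute values gives
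\begin{equation}\label{mean}
\sum_{\sigma\in\mathrm{Cl}_c}W(\sigma)\chi(\sigma)I(\sigma)=0.
\end{equation}

Let $e(\sigma)$ be the order of $\xi(\sigma)^{e_0}$. Up to a root of unity, $W(\sigma)$ is the normalized trace of $\xi(\sigma)$ to the $e_0$-th cyclotomic field. So it vanishes unless $e(\sigma)$ is squarefree, and $|W(\sigma)|\le1/\phi(e(\sigma))$. Therefore
\begin{equation}\label{l1}
\sum_\sigma|W(\sigma)|\le|\ker\xi^{e_0}|\cdot2^{\nu(|\mathrm{Cl}_c|)}\ll J(\chi).
\end{equation}
The group $C_{c_1}$ injects into $\mathrm{Cl}_c$, because $\mu_K$ injects into $C_{\fq_0}$. We split (\ref{mean}) into three parts.

{\bf The subgroup $C_{c_1}$.} For $\sigma\in C_{c_1}$, apply Lemma \ref{hecke} with conductor $c/c_1$ to the function $\varphi(g\sigma g_{c_1})\overline{\varphi(gg_{c_1})}$. The term with $\omega$ vanishes because $\pi\not\cong\pi\otimes\omega$. Two distinct neighbors of a vertex are at distance $2$, so
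$$I(\sigma)=\|\varphi\|_2^2\prod_{\sigma_\fq\ne1}s_\fq(2)+O(\N c_1^2\,q_0^{-1/5}).$$
Each $\chi\xi^{j-1}$ is nontrivial on each $C_\fq$. Hence this part of (\ref{mean}) equals
$$\|\varphi\|_2^2\prod_{\fq|c_1}(1-s_\fq(2))+O(q_0^{-1/6}),$$
where we have used (T2). By (\ref{sph}) the product is at least $1/J(\chi)$.

{\bf The other $Y$-short classes.} Let $\sigma'$ be a representative as in the definition. Its valuations determine its class up to $C_{c_1}$, so there are at most $Y^{O(1)}|C_{c_1}|$ such classes. Since $\sigma\notin C_{c_1}$, the valuations are not all zero. Choose $\alpha\in T(F)$ with the same valuations as $\sigma'^{h_T}$. It is non-torsion and $h(\alpha)\ll\log Y$.

If $\sigma^e=1$ in $\mathrm{Cl}_c$, then $\sigma'^e$ is the product of some $\beta\in T(F)$ and a unit which is trivial in $C_c$. As $\sigma'$ is trivial in $C_{\fq_0}$, so is $\beta$. Since $\alpha^e/\beta^{h_T}\in\mu_K$, condition (T3) gives $e\gg q_0^{1/3}$. Thus $e(\sigma)\gg q_0^{1/3}/J(\chi)$, and $W(\sigma)\ll q_0^{-1/4}$. This part of (\ref{mean}) is $O(q_0^{-1/6})$.

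{\bf The remaining classes.} By Proposition \ref{mix} and (\ref{l1}), they contribute $O(J(\chi)\exp(-\Lambda^{1/10}))$.

Altogether (\ref{mean}) gives
$$J(\chi)^{-1}\ll q_0^{-1/6}+J(\chi)\exp(-\Lambda^{1/10}),$$
which contradicts (T1) for large $X$.
\end{proof}

\subsection{Central derivatives}\label{s4,s2}
Now let all $k_v=1$ and $r=0$, and let $\CX=\CX(S,\eta)$ be a family with $|\Sigma|$ odd. Then $\Sigma$ contains every infinite place. Fix one of them, $\tau$. Let $\CX^\pm$ be the families obtained by changing $\eta$ at $\tau$ to $r_\tau=\pm1$; we take $S$ large enough for these infinity types too. For both of them the set $\Sigma$ is replaced by $\Sigma-\{\tau\}$. So the preceding sections apply to $\CX^\pm$, and $M$ is a Shimura curve over $F\cong\tau(F)$.

We work in the tower of these curves over all levels, on which $G(\BA_f)$ acts on the right. The points fixed by $T(F)$ are the $x^\pm t$ with $t\in T(\BA_f)$, where $x^+$ and $x^-$ come from the two fixed points of $T(F)$ in $\BC-\BR$. Choose nonzero algebraic tangent vectors $v^\pm$ at $x^\pm$. Let $\theta\ne0$ be a holomorphic differential in $\pi^B_f$ which is a pure tensor, is defined over a number field, is spherical outside $S$, and transforms by $\eta^{-1}$ at the finite places of $S$. With a suitable labeling of the signs, the functions
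$$\varphi^\pm(g)=\theta(v^\pm g)\qquad(g\in G(\BA_f))$$
give special vectors for $\CX^\pm$ as in Lemma \ref{rational}. We use them to define $P(\chi')$ for $\chi'\in\CX^\pm$.

We need three facts on integral models. They are stated in the references for the group $B^\times$, whose curves are \'etale covers of ours, and one may pull everything back to those curves.

{\bf I1.} Fix a finite place $v$ and a level at $v$. The curves of small enough level away from $v$ have integral models at $v$, with finite \'etale transition maps and an action of $G(\BA_f^v)$, and CM points are integral on them. For almost all $v$ this holds starting from the level $U$, and the models are smooth (\cite{Ca}, \cite{BZ}, \cite{YZ} Section 4).

{\bf I2.} At such a smooth place, the completed local rings are the deformation rings of a divisible $\CO_v$-module of height two, and Hecke operators at $v$ act by isogenies of this module (loc.\ cit.).

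{\bf I3.} If moreover $v=\fq$ is inert in $K$, then $x^+$ has supersingular reduction. By the congruence relation \cite{Ca}, its $q+1$ neighbors $x^+ug_\fq$, $u\in C_\fq$, all reduce to the Frobenius image of that reduction. They are quasi-canonical liftings of level one. So a coordinate on their residue disc takes at each of them a value which is a uniformizer of the totally ramified extension of degree $q+1$ (Gross \cite{Gr}).

\begin{lem}\label{size}
If $\chi'\in\CX^\pm$ has conductor $m$, then $h(P(\chi'))\ll\log(2\N m)$.
\end{lem}
\begin{proof}
Represent $\mathrm{Cl}_m$ by elements $t=t_iu$, where the $t_i\in T(F_S)$ form a fixed finite set and $u$ is a unit supported at $m$. Then $\chi'(t)^{h_T}$ is a root of unity times one of finitely many fixed numbers. There are $O(\N m^2)$ terms in $P(\chi')$. So it suffices to bound $\varphi^\pm(tg_m)$, uniformly in $t$, at every absolute value of $\Qb$.

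Over any complex embedding the curves are hyperbolic, and the maps in the tower and the Hecke operators are local isometries. Since $\theta$ is bounded in the hyperbolic metric, $\varphi^\pm(tg_m)=O(1)$.

Consider an absolute value above a finite place $v$. Integral tangent vectors lift through \'etale maps. Hence by I1 the numbers $\varphi^\pm(g)$ are bounded when $g_v$ stays in finitely many cosets of $U_v$. For almost all $v$ they are integral when $g_v\in U_v$. If $v=\fq$ divides $m$ and is not one of the finitely many exceptions, then by I2 the element $ug_\fq$ acts by an isogeny of degree $q$. Through the Kodaira--Spencer isomorphism it introduces at most a denominator $q$ in the tangent vector. So a fixed integer times $\N m\cdot\varphi^\pm(tg_m)$ is an algebraic integer.
\end{proof}

Let $\mathcal A$ be the simple abelian variety over $F$ attached to $\pi$, with its action of the Hecke field $\BQ(\pi)$. Consider the maps $f$ from the compactified curves to $\mathcal A$ which send the Hodge class to zero. By the Gross--Zagier formula of Yuan--Zhang--Zhang (\cite{YZZ}, Chapter 1) and the positivity of the height pairing, $L'(1/2,\pi\times\pi_\chi)=0$ if and only if
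\begin{equation}\label{gz}
\int_{[T]}f(x^+t)\otimes\chi(t)\,dt=0\quad\text{in }\mathcal A(\Qb)\otimes_{\CO_{\BQ(\pi)}}\Qb\quad\text{for all }f.
\end{equation}
The integral is a finite sum. In particular this vanishing is preserved when an automorphism of $\Qb$ is applied to the coefficients of the pair $(\pi,\chi)$. The set $\Sigma$, and so the tower of curves, is preserved too.

Let $\fq$ be an inert prime of degree one with $q$ large. Choose $\iota:\Qb\to\BC_q$ inducing $\fq$ on $\tau(F)$. Let $\CO$ be the ring of integers of the completed maximal unramified extension of $\BQ_q$, and let $\varpi^{q+1}=q$. By (\ref{rec}) the inertia group acts on the points $y_u=x^+ug_\fq$ through a surjection $\gamma\mapsto t_\gamma$ onto $C_\fq$. So there is a faithful character $\kappa:C_\fq\to\CO^\times$ with $\gamma\varpi=\kappa(t_\gamma)\varpi$. We say that $\chi$ is \emph{normalized} at $\fq$ if $\iota\chi=\kappa^{-1}$ on $C_\fq$.

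\begin{prop}[Congruence]\label{cong}
Let $\chi\in\CX$ have conductor $\fq m$ and be normalized at $\fq$. If $L'(1/2,\pi\times\pi_\chi)=0$, then there is a $\chi'\in\CX^+\cup\CX^-$ of conductor $m$ such that
$$\chi'|C_m=\chi|C_m\qquad\text{and}\qquad|\iota P(\chi')|\le1/q.$$
\end{prop}
\begin{proof}
We drop $\iota$ and work in the tower with level $U_\fq$ at $\fq$. As $q$ is large, $\theta$ is integral, the vectors $v^\pm$ generate the integral tangent lines, $\mathcal A$ has good reduction, and $q\nmid h_T$. The point $x^+$ is defined over $\CO$. Its Frobenius conjugate $x'$ is fixed by $T(F)$, so $x'=x^\pm t_0$ for some sign and some $t_0\in T(\BA_f^\fq)$. By I3 we can choose a coordinate $z$ over $\CO$ on the residue disc of $x'$ with $z(x')=0$ and $z(y_1)=\varpi$. Then $z(y_u)=\kappa(u)\varpi$.

Take representatives $t$ of $\mathrm{Cl}_m$ which are trivial at $\fq$. On this disc expand the following sum of translates of $\theta$:
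$$\sum_t\chi(t)\,(tg_m)\theta=\sum_{i\ge1}a_iz^{i-1}dz.$$
The $a_i$ are integral by I1, and
\begin{equation}\label{a1coef}
a_1=\text{unit}\cdot\sum_t\chi(t)\varphi^\pm(t_0tg_m).
\end{equation}
The differential $\theta$ is a combination of pull-backs $f^*\theta_{\mathcal A}$ of one eigendifferential $\theta_{\mathcal A}$. The $q$-adic logarithm attached to $\theta_{\mathcal A}$, composed with $f$, is a primitive of $f^*\theta_{\mathcal A}$ on each residue disc. Applying this logarithm to (\ref{gz}) gives
$$0=\sum_{u\in C_\fq}\kappa(u)^{-1}\sum_{i\ge1}\frac{a_i}i(\kappa(u)\varpi)^i
=(q+1)\varpi\sum_{j\ge0}\frac{a_{1+j(q+1)}\,q^j}{1+j(q+1)}.$$
For $j=1$ the denominator is prime to $q$, and for $j\ge2$ it is less than $q^j$. Hence $a_1\equiv0\pmod q$.

It remains to identify (\ref{a1coef}) with a period. For $\alpha\in T(F)$, let $\alpha^\fq$ be its image in $T(\BA_f^\fq)$. It fixes $x'$ and acts on the tangent line by $\lambda(\alpha)=(\alpha/\bar\alpha)^{\pm1}$, and we have $\varphi^\pm(\alpha^\fq g)=\lambda(\alpha)\varphi^\pm(g)$ for $g\in G(\BA_f^\fq)$. It also sends $y_1$ to $y_{\alpha^{-1}}$. Comparing the two statements gives $\kappa(\alpha)\lambda(\alpha)\in1+q\CO$.

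The group $1+q\CO$ is torsion-free and uniquely $h_T$-divisible. So there is a unique character $\delta:T(\BA_f^\fq)\to1+q\CO$ which is trivial on units and satisfies $\delta(\alpha^\fq)=(\kappa\lambda)(\alpha)^{-1}$. Since $\chi(\alpha^\fq)=\kappa(\alpha)$, the character $\chi'=\chi\delta$ satisfies $\chi'(\alpha^\fq)=\lambda(\alpha)^{-1}$. It has algebraic values and agrees with $\chi$ on units away from $\fq$. Extended trivially at $\fq$, it is therefore the finite part of a character in $\CX^\pm$ of conductor $m$. Since $\chi'\equiv\chi\pmod q$, the sum in (\ref{a1coef}) is congruent to $\chi'(t_0)^{-1}P(\chi')$.
\end{proof}

\begin{prop}\label{deriv}
We have $L'(1/2,\pi\times\pi_\chi)=0$ for only $o(X^2)$ characters in $\CX(X)$.
\end{prop}
\begin{proof}
The pair $(\pi,\eta)$ has finitely many conjugates. Make the choices above for each of them. Take one field $E'$, Galois over $\BQ$ and containing $\BQ(\pi)$ and the values of $\eta$, which serves in Lemma \ref{rational} for all of them. Fix representatives $\gamma_i\in\Gal(\Qb/\BQ)$ of $\Gal(E'/\BQ)$. Fix $e_0$ such that the maximal abelian subfield of $E'$ lies in the $e_0$-th cyclotomic field.

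Let $\psi$ be a character of $C_m$ which is nontrivial on every factor. Let $\mathcal P(\psi)$ be the set of periods $P(\chi')$, where $\chi'$ belongs to one of the two families attached to some $(\pi^{\gamma_i},\eta^{\gamma_i})$, has conductor $m$, and restricts to $\psi^{\gamma_i}$. This set has $O(1)$ elements. By Proposition \ref{values},
\begin{equation}\label{zeros}
\#\{(m,\psi):\N m\le Z,\ 0\in\mathcal P(\psi)\}\ll Z^2(\log2Z)^{-1/30}\qquad(Z\ge1).
\end{equation}

Put $J_0=\exp((\log\Lambda)^3)$ and $Q_0=\exp((\log\Lambda)^4)$. By Lemma \ref{a3} we need only count those $\chi$ with $J(\chi)\le J_0$ and conductor $\fq m$, where $\fq$ is inert, $q>Q_0$, and $\chi$ is faithful on $C_\fq$. Suppose that the derivative vanishes for such a $\chi$, and put $\psi=\chi|C_m$. We claim that
\begin{equation}\label{claim}
\begin{array}{l}
\text{some $P\in\mathcal P(\psi)$ has $|\iota\gamma P|\le1/q$ for a proportion $\gg1/J_0$}\\
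\text{of the $\gamma\in\Gal(\Qb/\BQ)$.}
\end{array}
\end{equation}

Since $\chi$ is faithful on $C_\fq$, some conjugate $(\pi_1,\chi_1)$ of $(\pi,\chi)$ is normalized at $\fq$. For $j\equiv1\pmod{e_0n_\fq}$ prime to the order of $\chi$, the pair $(\pi_1,\chi_1^j)$ is another normalized conjugate in the same family. So Proposition \ref{cong} applies to it. Let $e$ be the order of $\psi$, and let $e_1=\gcd(e,e_0n_\fq)$. We have $e_1\le e_0J(\chi)$. The restrictions of the $\chi_1^j$ to $C_m$ include $(\chi_1|C_m)^\gamma$ for every $\gamma$ that fixes $E'$ and the $e_1$-th roots of unity. These $\gamma$ form a subgroup of index $O(J_0)$. By Lemma \ref{rational}, the period supplied for $\gamma$ is a root of unity times $\gamma\gamma'P$, where $P\in\mathcal P(\psi)$ and $\gamma'\in\Gal(\Qb/E')$ depends only on $\chi_1$. As $\mathcal P(\psi)$ has $O(1)$ elements, (\ref{claim}) follows.

Suppose first that $0\notin\mathcal P(\psi)$. Each $q$ satisfying (\ref{claim}) contributes $\gg(\log q)/J_0$ to $h(1/P)=h(P)$. By Lemma \ref{size} there are $O(J_0\Lambda)$ such primes for a given $\psi$. A pair $(\psi,\fq)$ comes from $O(q)=O(X/\N m)$ characters $\chi$. There are at most $\N m$ choices of $\psi$ for each $m$, and $\N m\le X/Q_0$. The total in this case is
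$$O(X^2J_0\Lambda/Q_0)=o(X^2).$$
By (\ref{zeros}), the number of $\chi$ with $0\in\mathcal P(\psi)$ is
$$\ll\sum_{q\le X}q\,(X/q)^2(\log(2X/q))^{-1/30}\ll X^2\Lambda^{-1/30}\log\Lambda,$$
which is also $o(X^2)$.
\end{proof}

\subsection{Main theorem}\label{s4,s3}
We can now put the families together.

\begin{thm}\label{main}
Let $F$, $K$ and $\pi$ be as in Section \ref{s1}, with $\pi\not\cong\pi\otimes\omega$, and let $r\in\BZ^d$. Let $\mathcal F_r^\pm(X)$ be the set of characters $\chi$ of $\BA_K^\times/K^\times\BA^\times$ of infinity type $r$ with $\N c(\chi)\le X$ and $\epsilon(\chi)=\pm1$. Each of these two sets is either empty for all $X$ or has $\asymp X^2$ elements for large $X$. We have
$$\#\{\chi\in\mathcal F_r^+(X):L(1/2,\pi\times\pi_\chi)=0\}=o(X^2).$$
If $\pi$ has parallel weight two, then also
$$\#\{\chi\in\mathcal F_0^-(X):L'(1/2,\pi\times\pi_\chi)=0\}=o(X^2).$$
\end{thm}
\begin{proof}
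Lemma \ref{a1} gives the size of the sets, and reduces both estimates to a single family $\CX(S,\eta)$. There the first follows from (\ref{wald}) and Proposition \ref{values}, and the second is Proposition \ref{deriv}.
\end{proof}

\begin{cor}
Let $\mathcal A$ be a modular elliptic curve over $F$ without complex multiplication over $\Qb$. For $100\%$ of the ring class characters $\chi$ of $K$, ordered by conductor,
$$\dim\,(\mathcal A(K^{\rm ab})\otimes\BC)^\chi=\ord_{s=1}L(\mathcal A/K,\chi,s)=\frac{1-\epsilon(\chi)}2.$$
\end{cor}
\begin{proof}
The second equality is Theorem \ref{main}. The first is known whenever the order of vanishing is at most one. For order zero it is proved in \cite{Ne2}. For order one it follows from \cite{YZZ} and \cite{Ne1}.
\end{proof}

\appendix
\section{Counting characters}

Here we prove the elementary estimates used above. There are $O(X/\N\mathfrak d)$ ideals of norm at most $X$ divisible by a given ideal $\mathfrak d$. If $\fq$ is unramified in $K$, at most $q^j$ characters of $T_\fq^0$ have conductor $\fq^j$. Hence $O(\N c)$ characters of a given infinity type have conductor $c$. We also use two standard bounds. The Brun--Titchmarsh inequality gives
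$$\sum_{q\le X,\ e|n_\fq}\frac1q\ll\frac{\log\Lambda}{\phi(e)}.$$
For a multiplicative function $g$ on admissible ideals with values in $[0,1]$, the bound of Halberstam--Richert \cite{HR} gives
$$\sum_{\N c\le X}g(c)\ll X\exp\Big(-\sum_{q\le X}\frac{1-g(\fq)}q\Big).$$

\begin{alem}\label{a1}
(1) Given $r$ and $\varepsilon>0$, there are a set $S$ and finitely many $\eta$ such that the families $\CX(S,\eta)$ contain all but $\varepsilon X^2$ of the characters of type $r$ with $\N c(\chi)\le X$.

\noindent(2) If one character of type $r$ has a given sign, then $\asymp X^2$ characters of type $r$ with $\N c(\chi)\le X$ have that sign.
\end{alem}
\begin{proof}
(1) If the prime-to-$S$ part of $c(\chi)$ is not admissible, then $p^2$ divides its norm for some prime $p$ not below $S$. This accounts for $O(X^2\sum_pp^{-2})$ characters, which is small for large $S$. Once $S$ is fixed, the ideals whose $S$-part has large norm have small density.

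(2) Twisting by a character $\xi$ which is trivial on $T_S^0$ does not change $\Sigma$. For squarefree $c$ prime to $S$, at least $|C_c|/|\mu_K|$ such $\xi$ have conductor dividing $c$. Summing over $\N c\le X$ gives $\gg X^2$ pairs $(c,\xi)$. Each $\xi$ occurs $O(X/\N c(\xi))$ times. So those with $\N c(\xi)\le\delta X$ account for $O(\delta X^2)$ pairs, and each of the others for $O(1/\delta)$. A small fixed $\delta$ gives the lower bound. The upper bound is clear.
\end{proof}

\begin{alem}\label{a2}
We have $\sum_{\chi\in\CX(X)}\log J(\chi)\ll X^2(\log\Lambda)^2$. All but $O(X^2\Lambda^{-1/30})$ characters in $\CX(X)$ are typical.
\end{alem}
\begin{proof}
Let $o_\fq$ be the order of $\chi|C_\fq$. Then
$$\log J(\chi)\le\sum_{\fq|c}\big(\nu(n_\fq)+\log(n_\fq/o_\fq)\big)+\sum_{\fq\fq'|c}\log\gcd(n_\fq,n_{\fq'}).$$
The mean of $\log(n_\fq/o_\fq)$ over the nontrivial characters of $C_\fq$ is at most $\sum_{p^j|n_\fq}p^{-j}\log p\ll\nu(n_\fq)$. Each character of $C_c$ comes from at most $h_T$ characters $\chi$ of conductor $c$. So the sum to be estimated is
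$$\ll X^2\sum_{q\le X}\frac{\nu(n_\fq)}q+X^2\sum_{p^j}\log p\,\Big(\sum_{q\le X,\ p^j|n_\fq}\frac1q\Big)^2\ll X^2(\log\Lambda)^2.$$
This also bounds the number of failures of (T1).

Since $\sum_{\N c\le X}\log\N c_1\ll X\Lambda^{1/7}$, condition (T2) fails for $O(X\Lambda^{-2/35})$ ideals.

There are $O(X\Lambda^{-1/2})$ ideals with no prime factor of norm at least $\exp(\Lambda^{1/2})$. There are $\exp(O(\Lambda^{1/6}))$ elements $\alpha$ in (T3), and $(\alpha/\bar\alpha)^e-1$ has $O(e\Lambda)$ prime factors. So at most $Q^{2/3}\exp(O(\Lambda^{1/6}))$ primes of norm at most $Q$ violate the condition on orders. The sum of $1/q$ over those with $q\ge\exp(\Lambda^{1/2})$ is $O(1/\Lambda)$. Hence (T3) fails for $O(X\Lambda^{-1/2})$ ideals.
\end{proof}

\begin{alem}\label{a3}
All but $o(X^2)$ characters in $\CX(X)$ satisfy $J(\chi)\le\exp((\log\Lambda)^3)$ and are faithful on $C_\fq$ for some inert prime $\fq|c$ with $q>Q_0=\exp((\log\Lambda)^4)$.
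\end{alem}
\begin{proof}
The first condition follows from Lemma \ref{a2}. For inert $\fq$, exactly $q-\phi(q+1)$ nontrivial characters of $C_\fq$ are not faithful. Apply the Halberstam--Richert bound with $g(\fq)=1-\phi(q+1)/q$ for inert $\fq$ with $q>Q_0$, and $g(\fq)=1$ otherwise. The second condition fails for
$$\ll X^2\exp\Big(-\sum_{Q_0<q\le X,\ \fq\text{ inert}}\frac{\phi(q+1)}{q^2}\Big)$$
characters. We have $\phi(q+1)\gg q/\log\log q$, and half of the primes are inert. So the sum is $\gg\log\log\log X-\log\log\log Q_0$, which tends to infinity.
\end{proof}

\begin{thebibliography}{YZZ}

\bibitem[AI]{AI} F. Andreatta and A. Iovita, \emph{Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field}, Comment. Math. Helv. 99 (2024).

\bibitem[BDP]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).

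\bibitem[BBK]{BBK} V. Blomer, F. Brumley and I. Khayutin, \emph{The mixing conjecture under GRH}, arXiv:2212.06280.

\bibitem[BZ]{BZ} J.-F. Boutot and T. Zink, \emph{The $p$-adic uniformization of Shimura curves}, preprint, Bielefeld, 1995.

\bibitem[BH]{BH} A. Burungale and H. Hida, \emph{Andr\'e--Oort conjecture and nonvanishing of central $L$-values over Hilbert class fields}, Forum Math. Sigma 4 (2016).

\bibitem[BT]{BT} A. Burungale and Y. Tian, \emph{Horizontal non-vanishing of Heegner points and toric periods}, Adv. Math. 362 (2020).

\bibitem[CST]{CST} L. Cai, J. Shu and Y. Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory 8 (2014).

\bibitem[Ca]{Ca} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem[Ch]{Ch} G. Chinta, \emph{Analytic ranks of elliptic curves over cyclotomic fields}, J. Reine Angew. Math. 544 (2002).

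\bibitem[CV]{CV} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem[De]{De} P. Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, Exp. 389, Lecture Notes in Math. 244, 1971.

\bibitem[Ed]{Ed} B. Edixhoven, \emph{Special points on the product of two modular curves}, Compositio Math. 114 (1998).

\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[Gr]{Gr} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).

\bibitem[HR]{HR} H. Halberstam and H.-E. Richert, \emph{On a result of R. R. Hall}, J. Number Theory 11 (1979).

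\bibitem[Ha]{Ha} M. Harris, \emph{Arithmetic vector bundles and automorphic forms on Shimura varieties I, II}, Invent. Math. 82 (1985); Compositio Math. 60 (1986).

\bibitem[Hs]{Hs} M.-L. Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. 19 (2014).

\bibitem[Kh]{Kh} I. Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. 189 (2019).

\bibitem[Ki]{Ki} K.-S. Kim, \emph{Mixing of ring class packets on quaternionic quotients}, arXiv:2612.43346.

\bibitem[LZZ]{LZZ} Y. Liu, S. Zhang and W. Zhang, \emph{A $p$-adic Waldspurger formula}, Duke Math. J. 167 (2018).

\bibitem[MV1]{MV1} P. Michel and A. Venkatesh, \emph{Equidistribution, $L$-functions and ergodic theory: on some problems of Yu. Linnik}, Proceedings of the ICM, Madrid, 2006.

\bibitem[MV2]{MV2} P. Michel and A. Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, Clay Math. Proc. 7, 2007.

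\bibitem[Mo]{Mo} B. Moonen, \emph{Linearity properties of Shimura varieties II}, Compositio Math. 114 (1998).

\bibitem[Ne1]{Ne1} J. Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem[Ne2]{Ne2} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).

\bibitem[Ro]{Ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and anticyclotomic towers}, Invent. Math. 75 (1984).

\bibitem[Te]{Te} N. Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. 157 (2011).

\bibitem[Var]{Var} Y. Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).

\bibitem[Vat]{Va} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. 148 (2002).

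\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).

\bibitem[Xue]{Xue} H. Xue, \emph{Central values of $L$-functions over CM fields}, J. Number Theory 122 (2007).

\bibitem[YZ]{YZ} X. Yuan and S. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018).

\bibitem[YZZ]{YZZ} X. Yuan, S. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies 184, Princeton, 2013.

\end{thebibliography}

\end{document}
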